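\documentclass[11pt, reqno]{amsart}

\usepackage[margin=1.0in]{geometry}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\jtau}{\langle \tau\rangle}
\newcommand{\Hh}{\dot H^{1/2}}
\newcommand{\src}[1]{[\![#1]\!]}

\let\div\relax
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\div}{div}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
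\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}

\title{Global solutions for three-dimensional gravity water waves with vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct global solutions of the three-dimensional gravity water wave equations with nonzero, compactly supported vorticity of any prescribed Sobolev regularity. Given a small localized axisymmetric irrotational wave and finitely many Arnold-stable vortex rings with distinct speeds, we find a solution on $0\le t<\infty$ in which the rings descend to infinite depth and the rest of the flow converges to the given wave. The rings may be arbitrarily strong. Taking them weak, we show that every small localized axisymmetric irrotational datum is a limit of rotational data whose solutions are global and whose free surfaces decay at the linear rate.
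\end{abstract}

\maketitle

\section{Introduction}

We consider an ideal fluid of infinite depth which at time $t$ fills the region
$\D_t=\{(x,y)\in\R^2\times\R : y<h(t,x)\}$. Its velocity $v$ and pressure $p$ solve:
\begin{alignat}{2}
 \pa_t v+v\cdot\nabla_{x,y}v=-\nabla_{x,y}p-ge_3,\qquad \div v&=0 &&\quad\text{ in }\D_t,\label{mom}\\
 \pa_t h+v^1\pa_1h+v^2\pa_2h=v^3,\qquad p&=0 &&\quad\text{ on }\pa\D_t,\label{bdy}
\end{alignat}
where $g>0$ is the acceleration of gravity. The vorticity is $\omega=\curl v$. Local well-posedness in Sobolev spaces holds under the Taylor sign condition:
\begin{equation}\label{tsc}
 -\pa_y p\ge c>0\quad\text{ on }\pa\D_t;
\end{equation}
see \cite{Wu1999} for irrotational flows and \cite{CL,Lindblad,CS,ZZ} for flows with vorticity.

When $\omega=0$ the problem is a dispersive equation on the surface. Germain--Masmoudi--Shatah \cite{GMS} and Wu \cite{Wu2011} proved that small localized data then lead to global solutions which decay like $1/t$. See \cite{IPT} for a recent result without localization.

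Vorticity does not disperse, and the long-time results which allow for it in three dimensions hold on finite intervals. For data of size $\ve_0$ with localized vorticity of size $\ve_1$ vanishing on the surface, Ginsberg \cite{Gin} obtained a lifespan of order $\min(\ve_1^{-1/3},\ve_0^{-N})$. Ginsberg--Pusateri \cite{GP} improved this to $\ve_1^{-1+}$, which is just short of the time the vorticity needs to turn over once. In two dimensions, lifespans of order $\ve^{-2}$ were proved by Ifrim--Tataru \cite{IT} for constant vorticity and by Su \cite{Su} for a pair of point vortices moving downward. Recently Su--Su--Wang \cite{SSW} proved that in the latter situation the solution is global.

A point vortex has no internal dynamics, and it has no counterpart here, since a circular vortex filament of zero thickness moves with infinite speed. Distributed vorticity is harder to control. A perturbed vortex ring can leave a tail behind it \cite{CJ}, and for two-dimensional capillary-gravity waves the vorticity gradient can grow double exponentially from arbitrarily small data \cite{Tu}. One can place the compactly supported steady flows of Gavrilov \cite{Gav} under a flat surface at rest. However, we know of no earlier global solution of \eqref{mom}--\eqref{bdy} with finite energy in which dispersing waves coexist with nonzero vorticity.

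In this paper we construct such solutions, with prescribed behavior as $t\to\infty$. The asymptotic state consists of a wave and a finite number of vortex rings, which we now describe.

Write $\jt=1+t$ and $S=\frac12t\pa_t+x\cdot\nabla$, where $\nabla=(\pa_1,\pa_2)$. We let $\Gamma^\alpha$ stand for any product of $|\alpha|$ of the vector fields $\pa_t,\pa_1,\pa_2,S$. Throughout the paper $\delta=1/100$.

\begin{defi}\label{wavedef}
Let $(v^0,h^0)$ be an axisymmetric solution of \eqref{mom}--\eqref{bdy} on $[0,\infty)$ with $v^0=\nabla_{x,y}\Phi^0$. Let $\varphi^0$ and $(V^0,B^0)\in\R^2\times\R$ be the traces of $\Phi^0$ and $v^0$ on the surface. The solution is \emph{$(N,\ve)$-dispersive} if for $|\alpha|\le N$:
\begin{equation}\label{disp}
 \sqrt g\,\|\Gamma^\alpha h^0\|_{L^2}+\|\Gamma^\alpha\varphi^0\|_{\Hh}\le\ve\jt^{\delta},
 \qquad
 \|\Gamma^\alpha(\sqrt g\,h^0,V^0,B^0)\|_{L^\infty}\le\ve\jt^{-1}.
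\end{equation}
\end{defi}

The fluid at rest is an example. By the irrotational global theory, for $g=1$ and any $N,\ve$, so is every solution with sufficiently small, smooth and localized axisymmetric irrotational data. The precise statement is in Appendix \ref{irrsec}.

Axisymmetric flows without swirl are described in the coordinates $q=(\rho,z)$, where $\rho=|x|^2/2$ and $z$ is the height. A flow with stream function $A$ transports scalars by $\pa_t+\{A,\cdot\}$, where:
\begin{equation}
 \{A,F\}=\pa_zA\,\pa_\rho F-\pa_\rho A\,\pa_zF.
\end{equation}
Its vorticity is $-|x|\,\xi\, e_\theta$ with $\xi=-(\pa_\rho^2+\frac1{2\rho}\pa_z^2)A$. We write $A=\G\xi$ for the solution given by the Biot--Savart law in $\R^3$. The operator $\G$ is symmetric with respect to $dq=d\rho\,dz$.

\begin{defi}\label{ringdef}
A \emph{ring} consists of a smooth closed topological disc $K\subset\{\rho>0\}$, a speed $W>0$, a function $f\in C^\infty(\R)$ with $f=0$ on $(-\infty,0]$ and $f'>0$ on $(0,\infty)$, and a function $\Psi\in C^\infty(K)$ such that for some constant $c_0$:
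\begin{equation}\label{steady}
 \Psi=\G\bar\xi-W\rho-c_0\ \text{ on }K,\qquad \bar\xi=f(\Psi)\mathbf 1_K.
\end{equation}
We require that $\Psi$ is a negative constant on $\pa K$, and that its only critical point is a nondegenerate positive maximum. Put $\mu=f'(\Psi)$. The ring is \emph{stable} if:
\begin{equation}\label{arnold}
 \int_K\sqrt\mu\,u\ \G(\sqrt\mu\,u)\,dq<\int_Ku^2\,dq
\end{equation}
for every nonzero $u\in L^2(K)$ such that $\sqrt\mu\,u$ is orthogonal to $\rho$, $z$ and all powers $\Psi^l$, $l\ge0$.
\end{defi}

The velocity $\bar v$ generated by $\bar\xi$ is a smooth traveling wave for Euler's equations in $\R^3$, moving downward with speed $W$. Condition \eqref{arnold} is Arnold's criterion \cite{Arnold,Benjamin}: the second variation of the energy is negative among rearrangements with fixed impulse and center. In Appendix \ref{ringsec} we show that there are thin stable rings with every such profile $f$, up to scaling, and with every speed.

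For a function $F$ on the region below a graph $h$, we write $F^\flat(x,z)=F(x,z+h(x))$, which is defined on $\R^3_-=\{z<0\}$. Our main result is the following.

\begin{theorem}\label{mainthm}
Fix an integer $s\ge4$. There are $N$ and $\ve>0$, depending only on $s$, with the following property. For any $n\ge 1$ stable rings with distinct speeds $W_1,\dots,W_n$ there are constants $D_0,C$ so that if $g\ge1$, $D\ge D_0$ and $(v^0,h^0)$ is $(N,\ve)$-dispersive, then \eqref{mom}--\eqref{tsc} has an axisymmetric solution with:
\[
 h\in C([0,\infty);H^s(\R^2)),\qquad v^\flat\in C([0,\infty);H^s(\R^3_-)).
\]
Its vorticity is $\omega=-|x|\sum_i\xi_i(t,\rho,y+Z_i(t))\,e_\theta$, with $\xi_i(t)$ supported in $K_i$, and for all $t\ge0$:
\begin{multline}\label{mainest}
 \sqrt g\,\|h-h^0\|_{H^s}
 +\Big\|\Big(v-\sum_i\bar v_i(\cdot+Z_ie_3)\Big)^\flat-(v^0)^\flat\Big\|_{H^s}\\
 +\sum_i\|\xi_i-\bar\xi_i\|_{H^s}
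 +\sum_i\frac{|Z_i-W_i(D+t)|}{\jt}
 \le \frac{C}{D^{1/20}\jt^{5/4}}.
\end{multline}
\end{theorem}

No smallness is required of the rings. The next corollary concerns the small data regime.

\begin{cor}\label{maincor}
Let $g=1$ and $s\ge4$.
\begin{enumerate}
\item Every axisymmetric irrotational datum which is sufficiently small in the sense of \eqref{gpdata} is a limit in $H^s$ of data with nonzero compactly supported vorticity whose solutions exist for all $t\ge0$ and satisfy $\|h(t)\|_{W^{s-2,\infty}}\lesssim\jt^{-1}$.
\item For every $0<\ve_1\le1$ there is a solution on $[0,\infty)$ such that for all $t\ge0$:
\[
 \|v(t)\|_{H^s(\D_t)}+\|h(t)\|_{H^s}\le C\ve_1,\qquad \|\omega(t)\|_{L^2(\D_t)}\ge\ve_1/C,
\]
and the vorticity lies at a depth comparable to $1+\ve_1t$. The constant $C$, and a compact set containing the support of $\omega(0)$, are independent of $\ve_1$.
\end{enumerate}
\end{cor}

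The initial vorticity in the second part is of size $\ve_1$ in the weighted norm used in \cite{Gin}, and it turns over infinitely many times.

We make a few remarks on the scope of the theorem. It prescribes the solution at $t=\infty$, and it does not say that an open set of rotational data leads to global solutions. In this respect it is weaker than the result of \cite{SSW} for point vortices. For general data near ours, vorticity could be left behind at a bounded depth, and we have no control on its later effect on the surface. Axial symmetry is used in an essential way, through \eqref{arnold}. We also make no claim about negative times, in which the rings approach the surface.

Solving backward from infinity is the method used by Merle \cite{Merle} and Martel \cite{Martel} to construct multi-solitons. Ming--Rousset--Tzvetkov \cite{MRT} combined it with high order approximate solutions for irrotational capillary-gravity solitary waves, whose interaction is exponentially small. The closest work on the vorticity side is that of D\'avila--del Pino--Musso--Parmeshwar \cite{DDMP}, who constructed solutions of Euler's equations in $\R^2$ converging to two separating concentrated vortex pairs. There the interaction decays like a power of $t$, as it does here, and the vorticity is obtained with a logarithmic-type modulus of continuity. Arnold's quadratic form and accurate approximate solutions were used for thin rings on finite time intervals in \cite{DDMW,GS2}.

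\subsection{Outline of the proof}

We write $v$ as the sum of a potential flow, the field of the vorticity, and the field of its mirror image in $\{y=0\}$. This turns \eqref{mom}--\eqref{bdy} into the irrotational water wave system coupled to one transport equation for each ring. Since the rings are at depth $\sim t$, the coupling is of size $t^{-3/2}$, up to a small loss.

The main difficulty is that no fixed rate of decay is enough to control many derivatives of the vorticity. The flow in a ring is a shear, so each derivative of a perturbation costs a power of $t$. We therefore need an approximate solution with error $O(t^{-M})$ for arbitrarily large $M$, although we have no asymptotic expansion of the wave.

The key observation is that the wave acts on the rings \emph{adiabatically}. On the surface, time derivatives do not improve its decay. However, the velocity it induces at depth $\sim t$ is an integral over the surface against a kernel of width $\sim t$, and:
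\begin{equation}\label{trick}
 \frac t2\frac{d}{dt}\int_{\R^2}F\,dx=\int_{\R^2}(S+2)F\,dx.
\end{equation}
Bounds for the scaling field on the surface thus imply that, at the rings, each time derivative gains a factor $1/t$. In Section \ref{appsec} we use this to improve an approximate solution repeatedly. At each step we solve the linearized water wave equations from infinity, which preserves regularity with respect to $S$, and a time-independent linear problem in each ring.

The remaining error is removed by a Nash--Moser iteration. For this we must solve the full linearized system with only a polynomial loss in $t$, although the velocity gradient in the rings does not decay. This is done in Section \ref{ensec}. The energy is the sum of the energy of linearized water waves and Arnold's quadratic form. We write the vorticity of a ring as $f(J)$ and use the transported function $J$ as the unknown, so that we never divide by $f'$, which vanishes at the edge of the core.

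\section{Proof of the main theorem}\label{pfsec}

We write $\gamma=\sqrt g$, $d=D+t$ and $\Lambda=|\nabla|$, and we regard $\Hh(\R^2)$ as a subspace of $L^4$. All scalar unknowns on $\R^2$ are radial. Constants $C$, and a small constant $\kappa$, may depend on the rings and on the number of derivatives. They do not depend on $t$, $g$, $D$, the wave, or the parameter $\lambda$ below. We always assume that $D$ is sufficiently large. The integer $r\ge10$ is an absolute constant which accounts for losses of derivatives.

Our unknown is:
\[
 U=(h,\varphi,J,Z),\qquad J=(J_1,\dots,J_n),\quad Z=(Z_1,\dots,Z_n).
\]
Here $\varphi$ is the trace of the potential part of the velocity, $Z_i(t)$ is the depth of the $i$th ring, and $J_i(t)$ is a function on $K_i$ with $\xi_i=f_i(J_i)$. In Section \ref{eqsec} we derive a system:
\begin{equation}\label{system}
 \F(U):=\pa_tU-\X(U)=0,
\end{equation}
which we will solve near $U_0=\big(h^0,\varphi^0,(\Psi_i)_i,(W_i(D+t))_i\big)$.

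\begin{prop}\label{redprop}
Suppose that $U$ solves \eqref{system} and $|U-U_0|_{s+2r}\le CD^{-1/20}\jt^{-4/3}$, in the norm \eqref{norms} below. If $N\ge s+3r$ and $\ve$ is small, then $U$ determines a solution $(v,h)$ with the properties stated in Theorem \ref{mainthm}.
\end{prop}

For a perturbation $w=(\eta,\phi,j,\zeta)$ of $U$, or for a source term, we define at each time:
\begin{equation}\label{norms}
 |w|=\gamma\|\eta\|_{L^2}+\|\phi\|_{\Hh}+\sum_i\|j_i\|_{L^2(K_i)}+\jt^{-1}\sum_i|\zeta_i|,
 \qquad |w|_k=\sum_{|\alpha|\le k}|\pa^\alpha w|,
\end{equation}
where $\pa=(\pa_t,\nabla)$. We define $|w|_{k,S}$ in the same way with $\Gamma^\alpha$ in place of $\pa^\alpha$. On $j$ and $\zeta$, the symbol $\nabla$ means $\nabla_q$, and $S$ means $\frac12t\pa_t$. Given a large number $M$, we measure corrections and sources in the norms:
\[
 [w]_k=\sup_{t\ge0}\jt^{2M}|w|_k,\qquad \src{R}_k=\sup_{t\ge0}\jt^{3M}|R|_k.
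\]

We need three more propositions. The first is proved in Section \ref{ellsec}, together with Proposition \ref{redprop}.

\begin{prop}\label{nonprop}
If $k+r\le N$, $\ve$ is small and $|u|_r\le\kappa$, then:
\begin{equation}\label{leib}
 \big|\X''(U_0+u)[w,w']\big|_k\le C\jt^{2\delta}\sum|w|_{k_1+r}|w'|_{k_2+r}\prod_{l\ge3}|u|_{k_l+r}.
\end{equation}
The sum is over $k_1+k_2+\dots\le k$ with $k_l\ge1$ for $l\ge3$, and the product may be empty.
\end{prop}

The approximate solution is constructed in Section \ref{appsec}.

\begin{prop}\label{appprop}
Given integers $m$ and $M$, let $N$ be large and $\ve$ small, depending only on $m,M$. Then there is $U_a$ with:
\begin{equation}\label{appest}
 |U_a-U_0|_{m+3r}\le CD^{-1/10}\jt^{-4/3},\qquad \src{\F(U_a)}_{m+3r}\le CD^{-1/10}.
\end{equation}
\end{prop}

The linearized system is solved in Section \ref{ensec}.

\begin{prop}\label{linprop}
Given $m$, let $M$ be large depending only on $m$, and let $N,\ve,U_a$ be as in Proposition \ref{appprop}. Suppose that $\lambda\ge1$ and that for $k\le m+3r$:
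\begin{equation}\label{linhyp}
 [u]_k\le\kappa\lambda^{(k-2r)_+},\qquad \src{R}_k\le\lambda^k.
\end{equation}
Then $\F'(U_a+u)w=R$ has a solution with $[w]_k\le C\lambda^{k+r}$ for $k\le m+r$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Set $\beta=4(s+2r)$ and $m=8\beta$. Choose $M$ by Proposition \ref{linprop}, and then $N,\ve$ by Proposition \ref{appprop}. These depend only on $s$.

Let $\Sm_\lambda$ be convolution at scale $1/\lambda$ in time and space, applied to $j_i$ after a fixed Sobolev extension from $K_i$. We take the kernel smooth, compactly supported and radial in space, with integral one and vanishing moments of orders $1$ to $m+r$. We place its support so that $\Sm_\lambda u(t)$ only involves later times. Then:
\[
 [\Sm_\lambda u]_k\le C\lambda^{(k-k')_+}[u]_{k'},\qquad
 [(1-\Sm_\lambda)u]_{k'}\le C\lambda^{k'-k}[u]_k\quad(k'\le k\le m+r),
\]
and likewise for $\src{\cdot}$. In particular these norms satisfy the usual interpolation inequalities. Since $\jt^{2\delta-4M}\le\jt^{-3M}$, it follows from \eqref{leib} and \eqref{appest} that for $[u]_r\le\kappa/2$ and $k\le m$:
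\begin{equation}\label{tame}
 \src{\X''(U_a+u)[w,w']}_k\le C\big([w]_{k+r}[w']_r+[w]_r[w']_{k+r}+[u]_{k+r}[w]_r[w']_r\big).
\end{equation}

Define $\lambda_0$ by $\lambda_0^{-\beta}=CD^{-1/10}$, with $C$ from \eqref{appest}. Put $\lambda_{l+1}=\lambda_l^{3/2}$ and $\Sm_l=\Sm_{\lambda_l}$. Starting from $u_0=0$, let:
\[
 R_l=\F(U_a+u_l),\qquad \F'(U_a+\Sm_lu_l)w_l=-\Sm_lR_l,\qquad u_{l+1}=u_l+w_l.
\]
We claim that:
\begin{equation}\label{induct}
 \src{R_l}_0\le\lambda_l^{-\beta},\qquad
 \src{R_l}_m+[u_l]_{m+r}\le\lambda_l^{6\beta},\qquad
 [u_l]_{s+2r}\le\sum_{l'<l}\lambda_{l'}^{-\beta/2}.
\end{equation}
This holds for $l=0$. If it holds for $l$, then $\Sm_lu_l$ satisfies \eqref{linhyp} and $\src{\Sm_lR_l}_k\le C\lambda_l^{k-\beta}$. Proposition \ref{linprop} gives $w_l$ with:
\[
 [w_l]_k\le C\lambda_l^{k+r-\beta},\qquad k\le m+r.
\]
In particular $[w_l]_{s+2r}\le\lambda_l^{-\beta/2}$. With $u_l'=(1-\Sm_l)u_l$, Taylor's formula reads:
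\[
 R_{l+1}=(1-\Sm_l)R_l-\int_0^1\X''(U_a+u_l-\tau u_l')[u_l',w_l]\,d\tau
 -\int_0^1(1-\tau)\X''(U_a+u_l+\tau w_l)[w_l,w_l]\,d\tau.
\]
We have $\src{(1-\Sm_l)R_l}_0+[u_l']_r\le C\lambda_l^{6\beta-m}=C\lambda_l^{-2\beta}$. By \eqref{tame}:
\[
 \src{R_{l+1}}_0\le C\lambda_l^{4r-2\beta},\qquad
 \src{R_{l+1}}_m+[u_{l+1}]_{m+r}\le C\lambda_l^{8\beta}.
\]
Since $\beta>8r$ and $\lambda_0$ is large, the right-hand sides are at most $\lambda_{l+1}^{-\beta}$ and $\lambda_{l+1}^{6\beta}$. This proves \eqref{induct}.

Thus $u_l$ converges to a limit $u$ with $[u]_{s+2r}\le CD^{-1/20}$, and $\F(U_a+u)=0$. The theorem follows from Proposition \ref{redprop}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
For the first part, the irrotational solution is $(N,\ve)$-dispersive by Proposition \ref{irrprop}. By Proposition \ref{ringprop} there are stable rings with $\|\bar v\|_{H^s}$ arbitrarily small. We apply the theorem to one of them and take $D$ large. The decay of $h$ follows from \eqref{disp}, \eqref{mainest} and Sobolev embedding.

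For the second part, fix one stable ring and a large $D$, and apply the theorem with $g=\ve_1^{-2}$ and $(v^0,h^0)=0$. Then $(\ve_1v(\ve_1t),h(\ve_1t))$ is a solution with $g=1$. It has the stated properties because the constants in the theorem do not depend on $g$.
\end{proof}

\section{Derivation of the equations}\label{eqsec}

\subsection{The coupled system}
Let $|U-U_0|_r\le\kappa$. Then the depths $Z_i$ and the distances $|Z_i-Z_l|$, $i\ne l$, are comparable to $d$. Fix cutoffs $\chi_i$, compactly supported in the interior of $K_i$ and equal to one near $\{\Psi_i\ge0\}$. For small $\kappa$ we have $\chi_i=1$ near $\{J_i\ge0\}$, and we extend $\xi_i=f_i(J_i)$ by zero.

Let $\Phi$ be the harmonic function in $\D_t$ with finite Dirichlet energy and trace $\varphi$. We write:
\[
 G(h)\varphi=(\pa_y\Phi-\nabla h\cdot\nabla\Phi)|_{y=h},\qquad
 B=\pa_y\Phi|_{y=h}=\frac{G(h)\varphi+\nabla h\cdot\nabla\varphi}{1+|\nabla h|^2}.
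\]
The velocity will be $v=\nabla_{x,y}\Phi+v_\omega$, where $v_\omega$ is the Biot--Savart field of:
\[
 \sum_i\big(\xi_i(\rho,y+Z_i)-\xi_i(\rho,-y+Z_i)\big).
\]
The mirror images lie outside of $\D_t$, so $v$ has the vorticity stated in Theorem \ref{mainthm}.

Away from the plane $y=0$, the field generated by a unit mass of $\xi$ at $(\rho,0)$ is the gradient of the normalized solid angle:
\begin{equation}\label{sigma}
 \Sigma(x,y,\rho)=\frac1{4\pi}\int_{|x'|^2<2\rho}\frac{y\,dx'}{(|x-x'|^2+y^2)^{3/2}}.
\end{equation}
So in the slab $|y|\le1$, which contains the surface, $v_\omega=\nabla_{x,y}\Theta$ with:
\begin{equation}\label{theta}
 \Theta=\sum_i\int\xi_i\,\Sigma_i\,dq,\qquad
 \Sigma_i(x,y;q)=\Sigma(x,y-z+Z_i,\rho)-\Sigma(x,y+z-Z_i,\rho).
\end{equation}
The function $\Theta$ is harmonic and even in $y$.

Near the $i$th ring we use the coordinate $z=y+Z_i$, on a fixed ball centered at $(x,z)=0$ which contains the ring. The vertical velocity there, excluding the part generated by $\xi_i$ itself, is:
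\begin{multline}\label{bdef}
 b_i(x,z)=\pa_y\Phi(x,z-Z_i)+\sum_{l\ne i}\int\xi_l(q')\,\pa_y\Sigma(x,z-Z_i-z'+Z_l,\rho')\,dq'\\
 -\sum_l\int\xi_l(q')\,\pa_y\Sigma(x,z-Z_i+z'-Z_l,\rho')\,dq'.
\end{multline}
We regard $b_i$ as a function of $(\rho,z)$. The corresponding stream function is $-\bar b_i\rho+H_i^e$, where:
\[
 \bar b_i=b_i(0,0),\qquad H_i^e(\rho,z)=-\int_0^\rho\big(b_i(\rho',z)-\bar b_i\big)\,d\rho'.
\]
We also define the self-induced speed $\W(\xi)=\int\xi\,\pa_\rho\G\xi\,dq\big/\int\xi\,dq$. For every compactly supported $\xi$ with nonzero integral:
\begin{equation}\label{moments}
 \int q\,\{\G\xi-\W(\xi)\rho,\xi\}\,dq=0.
\end{equation}
Indeed, after an integration by parts the first component is $-\int\xi\,\pa_z\G\xi$, which vanishes by symmetry, and the second vanishes by the definition of $\W$. Comparing with \eqref{steady} shows that $\W(\bar\xi_i)=W_i$. Finally we set:
\begin{align}
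 H_i&=\Psi_i+\chi_i\big(\G\xi_i-\W(\xi_i)\rho-c_{0,i}-\Psi_i+H_i^e\big),\label{Hdef}\\
 \Theta'&=\sum_i\int\xi_i\,\{\G\xi_i-\bar b_i\rho+H_i^e,\Sigma_i\}\,dq,\label{thetap}
\end{align}
where the bracket acts in $q$. Since $H_i=\Psi_i$ near $\pa K_i$, the flow of $\{H_i,\cdot\}$ preserves $K_i$. The system \eqref{system} is:
\begin{align}
 \pa_th&=G(h)\varphi-\nabla\cdot\int_0^h\nabla\Theta\,dy,\label{heq}\\
 \pa_t\varphi&=-gh-\tfrac12|\nabla\varphi|^2+\tfrac12(1+|\nabla h|^2)B^2
 -\Big(\Theta'+\tfrac12|\nabla_{x,y}\Theta|^2+\nabla\varphi\cdot\nabla\Theta\Big)\Big|_{y=h},\label{phieq}\\
 \pa_tJ_i&=-\{H_i,J_i\},\label{Jeq}\\
 \pa_tZ_i&=\W(\xi_i)-\bar b_i.\label{Zeq}
\end{align}
We write $\X=\X_0+\X_1$, where $\X_1$ collects the terms containing $\Theta$, $\Theta'$, $H_i^e$ or $\bar b_i$. Thus $\X_0$ describes irrotational waves and free rings, and $\pa_tU_0=\X_0(U_0)$.

\begin{lemma}\label{eulerlem}
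If $U$ solves \eqref{heq}--\eqref{Zeq}, then $(v,h)$ solves \eqref{mom}--\eqref{bdy}.
\end{lemma}

\begin{proof}
In the frame of the $i$th ring, the stream function of the velocity is $\G\xi_i-\bar b_i\rho+H_i^e-(\pa_tZ_i)\rho$. By \eqref{Zeq} it equals $H_i$, up to a constant, near the support of $\xi_i$. By \eqref{Jeq}, $\xi_i$ is therefore transported by $v$, which is the vorticity equation for flows without swirl. Since $\D_t$ is simply connected, \eqref{mom} holds for some $p$. Differentiating \eqref{theta} gives:
\[
 \pa_t\Theta=\sum_i\int\xi_i\{H_i+(\pa_tZ_i)\rho,\Sigma_i\}\,dq=\Theta'.
\]
Near the surface $v=\nabla_{x,y}(\Phi+\Theta)$, so we may normalize $p$ by $-p=\pa_t(\Phi+\Theta)+\frac12|v|^2+gy$ there.

As $\Theta$ is harmonic and $\pa_y\Theta|_{y=0}=0$, the last term of \eqref{heq} contributes $(\pa_y\Theta-\nabla h\cdot\nabla\Theta)|_{y=h}$. So \eqref{heq} is the kinematic condition. Using it, together with $\pa_t\Phi|_{y=h}=\pa_t\varphi-B\pa_th$ and $\nabla\Phi|_{y=h}=\nabla\varphi-B\nabla h$, equation \eqref{phieq} becomes $p|_{y=h}=0$.
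\end{proof}

\subsection{The linearized system}
We now compute $\F'(U)w=R$ for $w=(\eta,\phi,j,\zeta)$ and $R=(R_h,R_\varphi,R_J,R_Z)$. We do not assume that $U$ is a solution. Put:
\[
 \psi=\phi-B\eta,\qquad \sigma_i=f_i'(J_i)j_i,\qquad W_{\sigma_i}=\W'(\xi_i)\sigma_i.
\]
The variation of $\Phi$ is the harmonic function with trace $\psi$. This is the good unknown used by Lannes \cite{Lannes}, and it gives his formula $G(h)\psi-\nabla\cdot(\eta\nabla\Phi|_{y=h})$ for the variation of $G(h)\varphi$.

Let $\dot\Theta,\dot\Theta',\dot H_i^e,\dot{\bar b}_i$ be the variations of $\Theta,\Theta',H_i^e,\bar b_i$, the first two regarded as functions on the slab. They depend on $w$ only through $(\psi,\sigma,\zeta)$. They contribute the terms:
\begin{equation}\label{Cdef}
\begin{aligned}
 \Cc_h&=-\nabla\cdot\int_0^h\nabla\dot\Theta\,dy,&\quad
 \Cc_\varphi&=-\big(\dot\Theta'+\nabla_{x,y}\Theta\cdot\nabla_{x,y}\dot\Theta+\nabla\varphi\cdot\nabla\dot\Theta\big)\big|_{y=h},\\
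 \Cc_{J_i}&=-\{\chi_i\dot H_i^e,J_i\},& \Cc_{Z_i}&=-\dot{\bar b}_i.
\end{aligned}
\end{equation}
Write $\tilde R=R+\Cc$. After subtracting $B$ times the first equation from the second, the linearizations of \eqref{heq}--\eqref{phieq} are:
\begin{equation}\label{linsurf}
 \pa_t\eta+\nabla\cdot(V\eta)-G(h)\psi=\tilde R_h,\qquad
 \pa_t\psi+V\cdot\nabla\psi+a\eta=\tilde R_\varphi-B\tilde R_h,
\end{equation}
where:
\begin{equation}\label{Va}
 V=\nabla(\Phi+\Theta)|_{y=h},\qquad
 a=g+(\pa_t+V\cdot\nabla)B+\big(\pa_y\Theta'+v\cdot\nabla_{x,y}\pa_y\Theta\big)\big|_{y=h}.
\end{equation}
If $U$ is a solution, then $a=-\pa_yp|_{y=h}$. For each ring, dropping the index and writing $D_H=\pa_t+\{H,\cdot\}$, we have:
\begin{equation}\label{linring}
 D_Hj+\{\chi(\G\sigma-W_\sigma\rho),J\}=\tilde R_J,\qquad \pa_t\zeta=W_\sigma+\tilde R_Z.
\end{equation}

\section{Elliptic estimates and bounds for the nonlinearity}\label{ellsec}

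\subsection{The Dirichlet-to-Neumann map}
The function $\Phi^\flat$ solves $\nabla_{x,z}\cdot(A\nabla_{x,z}\Phi^\flat)=0$ in $\R^3_-$, where:
\[
 A=A(\nabla h)=\begin{pmatrix}I&-\nabla h\\-\nabla h^T&1+|\nabla h|^2\end{pmatrix}.
\]
Moreover $\int\varphi'G(h)\varphi\,dx=\int A\nabla_{x,z}\Phi^\flat\cdot\nabla_{x,z}\Phi'$ for any finite energy extension $\Phi'$ of $\varphi'$. Let $\Pi$ be the orthogonal projection of $L^2(\R^3_-;\R^3)$ onto gradients of functions vanishing at $z=0$. Let $\mathcal E=\nabla_{x,z}e^{z\Lambda}\Lambda^{-1/2}$, which is an isometry on $L^2(\R^2)$ with $\Pi\mathcal E=0$. For small $\|\nabla h\|_{L^\infty}$ we obtain:
\begin{equation}\label{dn}
\begin{gathered}
 \nabla_{x,z}\Phi^\flat=\big(1+\Pi(A-I)\big)^{-1}\mathcal E\Lambda^{1/2}\varphi,\\
 G(h)=\Lambda^{1/2}\M(\nabla h)\Lambda^{1/2},\qquad \M=\mathcal E^*A\big(1+\Pi(A-I)\big)^{-1}\mathcal E.
\end{gathered}
\end{equation}
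Thus $\M$ is an analytic function on a ball in $L^\infty$, with values in the bounded symmetric operators on $L^2$, and $\M(0)=1$. It is covariant under translations and dilations. So for each $\Gamma\in\{\pa_t,\pa_1,\pa_2,S\}$:
\begin{equation}\label{Mleib}
 \Gamma\big(\M(\nabla h)F\big)=\M(\nabla h)\Gamma F+\M'(\nabla h)[\Gamma\nabla h]F,
\end{equation}
and the derivatives of $\M$ obey the same rule. We also have $[S,\Lambda^{1/2}]=-\frac12\Lambda^{1/2}$. Consequently $\Gamma^\alpha G(h)\varphi$ and its variations are bounded in $\dot H^{-1/2}$ by products of $L^\infty$ norms of derivatives of $\nabla h$ and one $\Hh$ norm of a derivative of $\varphi$. With one more derivative they are bounded in $L^2$.

\subsection{The interaction between the surface and the rings}
We say that a function $\Xi(t,x,y)$ on the slab $|y|\le1$ has \emph{order} $l$ if:
\[
 |\Gamma^\alpha\nabla_{x,y}^{\alpha'}\Xi|\le C(d+|x|)^{-l-|\alpha'|}
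\]
for the derivatives under consideration. Suppose that $l\ge2$ and that the derivatives $\Gamma^\alpha h$ are bounded. By the chain rule, $\Gamma^\alpha(\Xi|_{y=h})$ is $O((d+|x|)^{-l})$. Its gradient is $O((d+|x|)^{-l-1})$, because every factor involving $h$ comes with a derivative $\pa_y$ on $\Xi$. Interpolating between $L^2$ and $\dot H^1$:
\begin{equation}\label{order}
 \|\Gamma^\alpha(\Xi|_{y=h})\|_{L^\infty}\le Cd^{-l},\qquad
 \|\Gamma^\alpha(\Xi|_{y=h})\|_{\Hh}\le Cd^{1/2-l}.
\end{equation}

Let $|U-U_0|_{k+r,S}\le\kappa$ and $|\alpha|\le k\le N-r$. Then $|\Gamma^\alpha Z_i|\le Cd$. By \eqref{sigma}, $\Sigma_i$ and its derivatives in $\rho$ have order $2$, and each derivative in $z$ or $Z_i$ raises the order by one. In particular $\Theta$ has order $2$.

To estimate $b_i$, let $X=(x,z-Z_i)$ and $E_X(X')=(4\pi|X-X'|)^{-1}$. We differentiate Green's formula for $\Phi(X)$ in the vertical direction. Since $E_X$ is harmonic near the surface, we may integrate the double layer term by parts, and we find:
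\begin{equation}\label{green}
 \pa_y\Phi(X)=\int_{\R^2}(\nabla_{x',y'}E_X)(x',h(x'))\cdot\big(\nabla\varphi,-G(h)\varphi\big)(x')\,dx'.
\end{equation}
As a function of $X'$ the kernel has order $2$, and its derivatives in $X$ have order $3$. We apply powers of $\pa_t$ and $t\pa_t$ to \eqref{green} using \eqref{trick}. We then bound the kernel in $\Hh$ by \eqref{order}, and the second factor in $\dot H^{-1/2}$ by $C\jt^\delta$. The other terms of \eqref{bdef} are $O(d^{-3})$. Therefore:
\begin{equation}\label{best}
 |\Gamma^\alpha\bar b_i|\le C\jt^\delta d^{-3/2},\qquad
 \|\Gamma^\alpha H_i^e\|_{C^l(K_i)}\le C_l\jt^\delta d^{-5/2}\quad\text{ for every }l.
\end{equation}
It follows that $\Theta'$ also has order $2$.

\begin{lemma}\label{Slem}
If $k+r\le N$ and $|u|_{k+r,S}\le\kappa$, then:
\begin{align}
 |\X_0''(U_0+u)[w,w']|_{k,S}&\le C\jt^{2\delta}|w|_{k+r,S}|w'|_{k+r,S},\label{X0}\\
 |\X_1'(U_0+u)w|_{k,S}&\le C\jt^\delta d^{-3/2}|w|_{k+r,S},\label{X1}\\
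 |\X_1(U_0)|_{k,S}&\le C\jt^{\delta-1}d^{-3/2}.\label{X10}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Slem} and Proposition \ref{nonprop}]
The components of $\X$ are built from smooth functions, the operators $\M$, $\Lambda^{1/2}$, $\nabla$ and $\G$, and integrals against the kernels above. By interior elliptic regularity, $\G$ maps $H^k$ functions supported in the support of $\chi_i$ to $H^{k+2}(K_i)$. When we differentiate in $U$ and apply $k$ vector fields, the chain rule and \eqref{Mleib} distribute these among $U_0$, $u$ and the variations. Sobolev embedding and the orders of the operators cost at most $r$ further derivatives on each factor. This gives sums of the form \eqref{leib}, and it remains to track the powers of $\jt$, $d$ and $\gamma$.

We start with $\X_0$. Its $J$ and $Z$ components depend only on $J$, with bounds independent of $t$. In the other two components we estimate $h^0$ in $L^\infty$, and we bound the $\Hh$ norm of a product by its $H^1$ norm. These components are at most quadratic in $\varphi$, so they cost at most $\jt^{2\delta}$. The term $gh$ is linear and does not appear in $\X_0''$. Since $G(h)\varphi$ is linear in $\varphi$, each term of its second derivative contains a variation of $h$, which absorbs the weight $\gamma$. This proves \eqref{X0}.

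For $\X_1$, note that a variation of $Z_i$ has size at most $\jt|w|\le d|w|$, and that it raises the order of a kernel by one. Hence the variations of $\Theta$ and $\Theta'$ have order $2$, and those of $\bar b_i$ and $H_i^e$ satisfy \eqref{best}, with constants proportional to the norms of the variations. This handles the $J$ and $Z$ components. By \eqref{order}, the trace of $\Theta'$ contributes $d^{-3/2}$, and the rest of the $\varphi$ component contributes $\jt^\delta d^{-3}$. Every term of the $h$ component is the product of a coefficient of size $d^{-3}$ with $h$, $\nabla h$ or one of their variations. We put that factor in $L^2$ together with the weight $\gamma$, and get $\jt^\delta d^{-3}$. This proves \eqref{X1}, and the same argument for the second variation completes the proof of \eqref{leib}.

In \eqref{X10}, recall that the $Z$ component carries the weight $\jt^{-1}$. By the bounds just given, the only term which needs improvement is $\Theta'$. At $U_0$ we have $\int\bar\xi_i\{\Psi_i,\Sigma_i\}\,dq=0$, so by \eqref{steady}:
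\[
 \Theta'=\sum_i\int\bar\xi_i\big((\bar b_i-W_i)\pa_z\Sigma_i+\{H_i^e,\Sigma_i\}\big)\,dq.
\]
The first term has order $3$, and the second contains $H_i^e$. By \eqref{order} and \eqref{best}, the trace is $O(d^{-5/2})$ in $\Hh$.
\end{proof}

We also record the bounds needed for the linearized system.

\begin{lemma}\label{coeflem}
Let $U=U_a+u$ be as in Proposition \ref{linprop}, with $M\ge3$. For $|\alpha|\le m+r+3$, and with $C_m$ depending only on $m$:
\begin{equation}\label{coef}
 \|\pa^\alpha(\gamma\nabla h,V,B,a-g)\|_{L^\infty}\le C_m\ve\lambda^{(|\alpha|-3)_+}\jt^{-1},\qquad
 \|\pa^\alpha(J,H)\|_{L^\infty}\le C\lambda^{(|\alpha|-3)_+}.
\end{equation}
For each ring:
\begin{equation}\label{ringcoef}
 \|J-\Psi\|_{C^2}+\|H-\Psi\|_{C^2}+\|H^e\|_{C^2}\le C\kappa\jt^{-4/3},\qquad \|D_HJ\|_{C^1}\le C\jt^{-4}.
\end{equation}
If $|\alpha|\le m+r+1$ and $\pa^\alpha$ contains $l_0$ time derivatives, then:
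\begin{equation}\label{Cest}
 |\pa^\alpha\Cc|+|\nabla\pa^\alpha\Cc|\le C\jt^\delta d^{-3/2}\sum_{l\le l_0}\lambda^{|\alpha|-l}
 \Big(\|\pa_t^l\psi\|_{\Hh}+\|\pa_t^l\sigma\|_{L^2}+\jt^{-1}|\pa_t^l\zeta|\Big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{appest} and \eqref{linhyp}, $|U-U_0|_{k+r}\le2\kappa\lambda^{(k-r)_+}\jt^{-4/3}$. A nonempty product of such norms with $\sum k_l\le k$ obeys the same bound. For the irrotational solution, the quantities in the first part of \eqref{coef} are $\gamma\nabla h^0$, $V^0$, $B^0$ and $(\pa_t+V^0\cdot\nabla)B^0$, which are bounded by \eqref{disp}. By the preceding proof, passing to $U$ changes $k$ of their derivatives by at most:
\[
 C\lambda^{(k-r)_+}\big(\kappa\jt^{2\delta-4/3}+d^{-3}\big).
\]
This is acceptable once $\kappa$ and $1/D$ are small compared to $\ve$. The bounds for $J$, $H$ and $H^e$ follow in the same way from \eqref{Hdef} and \eqref{best}. The function $D_HJ$ is the $J$ component of $\F(U_a+u)$, so it is $O(\jt^{-2M})$ in $C^1$.

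Finally, \eqref{Cest} is the estimate \eqref{X1} for the terms \eqref{Cdef}. Here no spatial derivative falls on the variations. Indeed $\sigma$ and $\G\sigma$ enter only through integrals against smooth functions, and the variation of $\Phi$ is given by \eqref{green} with $\psi$ in place of $\varphi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{redprop}]
By Lemma \ref{eulerlem} we have a solution of \eqref{mom}--\eqref{bdy}. As in \eqref{coef}, $|a-g|\le C_0\ve\le\frac12$ with $C_0$ absolute, so \eqref{tsc} holds. The bounds for $h$, $\xi_i$ and $Z_i$ in \eqref{mainest} are immediate.

The field $v-\sum\bar v_i(\cdot+Z_ie_3)$ is the sum of $\nabla_{x,y}\Phi$, the Biot--Savart fields of $\xi_i-\bar\xi_i$, and the field of the mirror images. The last of these is $O(d^{-3/2})$ in $H^s(\D_t)$. For the first, we have:
\[
 \|(\nabla_{x,y}\Phi)^\flat-(\nabla_{x,y}\Phi^0)^\flat\|_{H^s(\R^3_-)}\le C\jt^\delta|U-U_0|_{s+r}.
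\]
Horizontal derivatives are estimated by \eqref{dn}, and vertical derivatives are then recovered from the elliptic equation. Since $\frac43-\delta>\frac54$, this proves \eqref{mainest}. Continuity in time follows in the same way, as the norm \eqref{norms} includes time derivatives.
\end{proof}

\section{Energy estimates}\label{ensec}

\subsection{The surface}
We consider the system \eqref{linsurf} with a general right-hand side:
\begin{equation}\label{model}
 \pa_t\eta+\nabla\cdot(V\eta)-G(h)\psi=F_1,\qquad \pa_t\psi+V\cdot\nabla\psi+a\eta=F_2.
\end{equation}
In the next lemma $\Gamma$ ranges either over $\pa_t,\pa_1,\pa_2,S$ or only over $\pa_t,\pa_1,\pa_2$. For $\lambda\ge1$ we write:
\[
 \|(\eta,\psi)\|_{k,\lambda}=\sum_{|\alpha|\le k}\lambda^{-|\alpha|}\big(\gamma\|\Gamma^\alpha\eta\|_{L^2}+\|\Gamma^\alpha\psi\|_{\Hh}\big).
\]

\begin{lemma}\label{surflem}
There is $\ve_k>0$, depending only on $k$, with the following property. Suppose that each $c\in\{\gamma\nabla h,V,a-g\}$ satisfies:
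\[
 \|\Gamma^\alpha c\|_{L^\infty}+\|\pa\Gamma^\alpha c\|_{L^\infty}\le\ve_k\lambda^{(|\alpha|-1)_+}\jt^{-1},\qquad|\alpha|\le k.
\]
Then there is an energy $E_k\sim\|(\eta,\psi)\|_{k,\lambda}^2$ so that solutions of \eqref{model} satisfy:
\begin{equation}\label{surfen}
 \Big|\frac{dE_k}{dt}\Big|\le\frac{E_k}{\jt}+C\|F\|_{k,\lambda}E_k^{1/2}.
\end{equation}
Moreover, whenever the right-hand side below is finite, there is a solution with:
\begin{equation}\label{surfsol}
 \|(\eta,\psi)(t)\|_{k,\lambda}\le C\int_t^\infty\Big(\frac{\jtau}{\jt}\Big)^{1/2}\|F(\tau)\|_{k,\lambda}\,d\tau.
\end{equation}
\end{lemma}

\begin{proof}
Let $E_0=\int(a\eta^2+\psi G(h)\psi)\,dx$. The terms $\int a\eta\,G(h)\psi$ cancel in its derivative, which leaves:
\[
 \frac{dE_0}{dt}=\int(\pa_ta+V\cdot\nabla a-a\nabla\cdot V)\eta^2+\int\psi\,[\pa_t,G(h)]\psi
 -2\int(V\cdot\nabla\psi)\,G(h)\psi+O\big(\|F\|_{0,\lambda}E_0^{1/2}\big).
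\]
The first term is $O(\ve_k\jt^{-1}E_0)$, and by \eqref{Mleib} so is the second. For the third, let $\Phi_\psi$ be the flattened harmonic extension of $\psi$. We use $V\cdot\nabla\Phi_\psi$ as an extension of $V\cdot\nabla\psi$ and integrate by parts in $x$:
\[
 \int(V\cdot\nabla\psi)\,G(h)\psi=\int_{\R^3_-}(A\nabla_{x,z}\Phi_\psi\cdot\nabla_{x,z}V^l)\,\pa_l\Phi_\psi
 -\frac12\int_{\R^3_-}\pa_l(V^lA)\nabla_{x,z}\Phi_\psi\cdot\nabla_{x,z}\Phi_\psi,
\]
with summation over $l=1,2$. This is also $O(\ve_k\jt^{-1}E_0)$.

Next we commute with the vector fields. In the case of $S$, we apply $S+\frac12$ to the first equation and $S$ to the second. This gives \eqref{model} for $(S\eta,(S-\frac12)\psi)$, up to terms containing $c$ or $Sc$. After applying $|\alpha|$ fields in this way, the commutator terms in the first and second equations have the forms:
\[
 \nabla\cdot(\Gamma^{\alpha'}V\,\Gamma^{\alpha''}\eta),\quad
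 \Lambda^{1/2}\M^{(l)}(\nabla h)[\cdots]\Lambda^{1/2}\Gamma^{\alpha''}\psi
 \qquad\text{and}\qquad
 \Gamma^{\alpha'}V\cdot\nabla\Gamma^{\alpha''}\psi,\quad
 \Gamma^{\alpha'}(a-g)\,\Gamma^{\alpha''}\eta.
\]
Here $|\alpha'|+|\alpha''|\le|\alpha|$ and $|\alpha''|<|\alpha|$. The $l\ge1$ arguments of $\M^{(l)}$ are derivatives of $\nabla h$, of total order $|\alpha'|$. Multiplication by a $W^{1,\infty}$ function is bounded on $H^{1/2}$, and $\Lambda^{1/2}$ maps $H^1$ to $L^2$. So in the norm $\|\cdot\|_{0,\lambda}$ each of these terms is at most:
\[
 C\ve_k\jt^{-1}\lambda^{(|\alpha'|-1)_++|\alpha''|+1}\|(\eta,\psi)\|_{k,\lambda}
 \le C\ve_k\jt^{-1}\lambda^{|\alpha|}\|(\eta,\psi)\|_{k,\lambda}.
\]
Let $E_k$ be the sum of the energies $E_0$ of the differentiated unknowns, with weights $\lambda^{-2|\alpha|}$. The constants above depend only on $k$, so \eqref{surfen} holds for small $\ve_k$.

Suppose that $F=0$ for $t\ge T$. We solve backward from zero data at time $T$, after adding $\nu\Delta\eta$ and $\nu\Delta\psi$ to the left-hand sides of \eqref{model}. By \eqref{Mleib}, these terms have the favorable sign in the estimate for spatial derivatives, up to errors bounded by $C\nu$ times the energy. So we may let $\nu\to0$. Regularity with respect to $\pa_t$ follows from the equations, and with respect to $S$ from difference quotients along the scaling group. Then \eqref{surfsol} follows from \eqref{surfen}. For general $F$ we cut off smoothly at $t\sim T$ and let $T\to\infty$.
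\end{proof}

\subsection{The rings}
We consider one ring, and we assume \eqref{ringcoef}. First we put the stability condition in a form which is preserved by small perturbations. There is an integer $n_0$ so that for all $u\in L^2(K)$:
\begin{equation}\label{coer}
 \int u^2-\int\sqrt\mu\,u\,\G(\sqrt\mu\,u)+n_0\sum_{\vartheta\in\{\rho,z,1,\Psi,\dots,\Psi^{n_0}\}}\Big(\int\sqrt\mu\,u\,\vartheta\Big)^2\ge\frac1{n_0}\int u^2.
\end{equation}
Otherwise we could take a weak limit of unit vectors violating this as $n_0\to\infty$. Since $\G$ is compact on $L^2(K)$, the limit $u$ would satisfy all the orthogonality conditions and $\int\sqrt\mu\,u\,\G(\sqrt\mu\,u)\ge1\ge\int u^2$. This contradicts \eqref{arnold}.

With $\sigma=f'(J)j$, define:
\[
 Q=\int f'(J)j^2-\int\sigma\,\G\sigma+n_0\sum_{\vartheta\in\{\rho,z,1,J,\dots,J^{n_0}\}}\Big(\int\sigma\vartheta\Big)^2,
 \qquad E^{\rm ring}=Q+\jt^{-5/2}\big(\|j\|_{L^2}^2+\zeta^2\big).
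\]
For small $\kappa$, the functions $J$ and $\sqrt{f'(J)}$ are uniformly close to $\Psi$ and $\sqrt\mu$. Applying \eqref{coer} to $u=\sqrt{f'(J)}\,j$ shows that $Q\sim\int f'(J)j^2\gtrsim\|\sigma\|_{L^2}^2$.

\begin{lemma}\label{ringlem}
Solutions of \eqref{linring} satisfy:
\[
 \Big|\frac{dE^{\rm ring}}{dt}\Big|\le\Big(\frac5{2\jt}+\frac C{\jt^{5/4}}\Big)E^{\rm ring}
 +C\big(\|\tilde R_J\|_{L^2}+\jt^{-1}|\tilde R_Z|\big)(E^{\rm ring})^{1/2}.
\]
\end{lemma}

\begin{proof}
Multiplying \eqref{linring} by $f'(J)$ gives:
\begin{equation}\label{sigmaeq}
 D_H\sigma+\{\G\sigma-W_\sigma\rho,\xi\}=f'(J)\tilde R_J+f''(J)(D_HJ)j=:R_\sigma.
\end{equation}
Let $\mathcal O$ denote terms bounded by $C(\|\sigma\|_{L^2}\|\tilde R_J\|_{L^2}+\jt^{-4}\|j\|_{L^2}^2)$. From \eqref{linring}, \eqref{sigmaeq} and the identity $\int\G\sigma\,\{\G\sigma,\xi\}=0$:
\begin{align*}
 \frac12\frac d{dt}\int f'(J)j^2&=\int\sigma\{J,\G\sigma\}-W_\sigma\int\sigma\,\pa_zJ+\mathcal O,\\
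 \frac12\frac d{dt}\int\sigma\,\G\sigma&=\int\sigma\{H,\G\sigma\}-W_\sigma\int\sigma\,\pa_z\G\xi+\mathcal O.
\end{align*}
By \eqref{ringcoef} and \eqref{steady}, both $\nabla(J-H)$ and $\pa_z(J-\G\xi)$ are $O(\jt^{-4/3})$. So the difference of the two lines is $O(\jt^{-4/3}\|\sigma\|_{L^2}^2)+\mathcal O$.

For the moments, we use the linearization of \eqref{moments} and the identity $\{\xi,J^l\}=0$:
\[
 \frac d{dt}\int\sigma q=\int\sigma\{H^e,q\}+\int R_\sigma q,\qquad
 \frac d{dt}\int\sigma J^l=\int\sigma D_H(J^l)+\int R_\sigma J^l.
\]
Altogether $|dQ/dt|\le C\jt^{-4/3}Q+\mathcal O$.

Finally, \eqref{linring} bounds the time derivative of $\|j\|_{L^2}$ by $C\|\sigma\|_{L^2}+\|\tilde R_J\|_{L^2}$, and that of $\zeta$ by $C\|\sigma\|_{L^2}+|\tilde R_Z|$. We have $\jt^{-5/2}(\|j\|_{L^2}+|\zeta|)\|\sigma\|_{L^2}\le C\jt^{-5/4}E^{\rm ring}$. The derivative of the weight $\jt^{-5/2}$ gives the remaining term in the statement.
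\end{proof}

To estimate derivatives of $j$ we need to know that the flow of $H$ stretches at most polynomially. The orbits of $\{\Psi,\cdot\}$ are the level curves of $\Psi$. Their period $2\pi/\Omega$ is a smooth positive function on $K$. Near the maximum this can be seen in Morse coordinates, where the field is a smooth nonvanishing multiple of the rotation field. We can therefore write:
\begin{equation}\label{circle}
 \{\Psi,\cdot\}=\Omega\,\pa_\theta,
\end{equation}
where $\pa_\theta$ generates a smooth area-preserving circle action $T_\theta$ on $K$, and $\Omega$ is invariant.

\begin{lemma}\label{flowlem}
For $0\le t\le\tau$, the Jacobian matrix of the flow of $\{H,\cdot\}$ from time $t$ to time $\tau$ is bounded by $C\jtau^{5/4}$.
\end{lemma}

\begin{proof}
Let $|\cdot|_*$ be a smooth metric which is invariant under $T_\theta$. Suppose that $D_HF=0$, and put:
\[
 Y=\{J,F\}^2+\jt^{-5/2}|dF|_*^2.
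\]
By Jacobi's identity, $D_H\{J,F\}=\{D_HJ,F\}=O(\jt^{-4}|dF|)$. The Lie derivative of $dF$ along $\Omega\pa_\theta$ is $\Omega\mathcal L_{\pa_\theta}dF+(\pa_\theta F)\,d\Omega$. By the invariance of the metric and \eqref{ringcoef}:
\[
 \big|D_H|dF|_*^2\big|\le C|\pa_\theta F||dF|+C\jt^{-4/3}|dF|^2\le C|\{J,F\}||dF|+C\jt^{-4/3}|dF|^2.
\]
Hence $|D_HY|\le(\frac52\jt^{-1}+C\jt^{-5/4})Y$. Along a trajectory this gives $Y(t)\le C(\jtau/\jt)^{5/2}Y(\tau)$, and so $|dF(t)|\le C\jtau^{5/4}|dF(\tau)|$. As $F(\tau)$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{linprop}}
By cutting off $R$ smoothly at $t\sim T$ and passing to a weak limit, we may assume that $R=0$ for $t\ge T$, provided that our bounds do not depend on $T$. We solve backward from zero data at time $T$. The system \eqref{linsurf}, \eqref{linring} consists of \eqref{model}, transport equations on the discs $K_i$ and ordinary differential equations. By \eqref{Cest} they are coupled through operators which are bounded on the spatial Sobolev spaces. So a solution exists by Picard iteration.

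Let $E=E_0+\sum_iE_i^{\rm ring}$. Since $\jt^{-1}|\zeta|\le C\jt^{1/4}E^{1/2}$, \eqref{Cest} gives $|\Cc|+|\nabla\Cc|\le C\jt^{-6/5}E^{1/2}$. By \eqref{coef} we may use Lemma \ref{surflem}, and with Lemma \ref{ringlem} we get:
\[
 \Big|\frac{dE}{dt}\Big|\le\Big(\frac5{2\jt}+\frac C{\jt^{6/5}}\Big)E+C|R|_1E^{1/2}.
\]
The coefficient of $1/\jt$ is an absolute constant, and $\jt^{-6/5}$ is integrable. Gr\"onwall's inequality gives $E^{1/2}\le C\lambda\jt^{1-3M}$.

We now show by induction on $k\le m+r+1$ that:
\begin{equation}\label{higher}
 |(\eta,\psi,j,\zeta)|_k\le C\lambda^{k+1}\jt^{p_k-3M},
\end{equation}
with exponents $p_k$ depending only on $k$, provided that $M$ is large compared to these exponents. The bound for $E$ gives the case $k=0$. Let $k\ge1$, and assume \eqref{higher} for all smaller values of $k$.

We first consider $\nabla^kj$. Differentiating \eqref{linring} shows that this covariant tensor is Lie transported by $\{H,\cdot\}$, with a source made of:
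\[
 \nabla^k\tilde R_J,\qquad \nabla^k\{\chi(\G\sigma-W_\sigma\rho),J\},\qquad \nabla^{l+1}H\,\nabla^{k+1-l}j\quad(2\le l\le k).
\]
Since $\G$ gains two derivatives, the $L^2$ norm of the source involves at most $k-1$ derivatives of $j$. By Lemma \ref{coeflem} and the induction hypothesis it is at most $C\lambda^{k+1}\jt^{p_{k-1}-3M}$. The flow preserves area, so Duhamel's formula and Lemma \ref{flowlem} give:
\[
 \|\nabla^kj(t)\|_{L^2}\le C\lambda^{k+1}\int_t^\infty\jtau^{5k/4+p_{k-1}-3M}\,d\tau.
\]

Next, the derivatives of $j$ and $\zeta$ of order $k$ which contain $\pa_t$ are read off from \eqref{linring}, by induction on the number of time derivatives. This only uses $k-1$ derivatives of $\psi$.

Finally we apply \eqref{surfen} to \eqref{linsurf}, with the fields $\pa_t,\pa_1,\pa_2$. By \eqref{Cest}, the source consists of terms which we have already bounded and a term of size $C\jt^{\delta-3/2}E_k^{1/2}$. Gr\"onwall's inequality completes the proof of \eqref{higher}.

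Since $\phi=\psi+B\eta$, we obtain $|w|_k\le C\lambda^{k+2}\jt^{p_{k+1}-3M}$ for $k\le m+r$. The proposition follows once $M$ is large compared to $p_{m+r+1}$. \qed

\section{The approximate solution}\label{appsec}

The linearization of \eqref{Jeq} at a free ring is $\pa_t+L$, where:
\[
 Lj=\big\{\Psi,\ j-\chi\big(\G(\mu j)-W_{\mu j}\,\rho\big)\big\},\qquad W_{\mu j}=\W'(\bar\xi)(\mu j).
\]

\begin{lemma}\label{staticlem}
There are linear maps $R\mapsto j^{(0)}$ and $R\mapsto j^{(1)}$, bounded on every $H^k(K)$, with:
\[
 Lj^{(0)}=0,\qquad R=j^{(0)}+Lj^{(1)}.
\]
\end{lemma}

\begin{proof}
Let $P$ denote the average over the circle action \eqref{circle}. It is an orthogonal projection on $L^2(K)$ which is bounded on $H^k(K)$ and commutes with multiplication by $\mu$. Consider the map on $H^k(K)\times\R^2$:
\[
 \mathcal T(j,\ell)=\Big(j-(1-P)\big[\chi\big(\G(\mu j)-\ell\cdot q\big)\big],\ \int\mu j\,q\,dq\Big).
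\]
It is a compact perturbation of the identity. Suppose that $\mathcal T(j,\ell)=0$. Applying $P$ gives $Pj=0$, so $\mu j$ is orthogonal to $\rho$, $z$ and all functions of $\Psi$. Integrating the first component against $\mu j$ gives $\int\mu j^2=\int\mu j\,\G(\mu j)$. By \eqref{arnold}, $j=0$ on $\{\Psi>0\}$. Then the linear function $\ell\cdot q$ is constant on the closed level curves in this set, so $\ell=0$, and hence $j=0$. Therefore $\mathcal T$ is invertible.

We claim that if $\mathcal T(j,\ell)$ has first component $F$ and $\int\mu\{\Psi,F\}\,q\,dq=0$, then $Lj=\{\Psi,F\}$. Indeed, with $\ell'=\ell-(W_{\mu j},0)$:
\[
 Lj=\{\Psi,F\}-\{\Psi,\chi\,\ell'\cdot q\}.
\]
We integrate this against $\mu q$. The left-hand side gives zero, by the linearization of \eqref{moments}. Thus:
\[
 0=\int q\,\{\bar\xi,\ell'\cdot q\}\,dq=(\ell_2',-\ell_1')\int\bar\xi\,dq,
\]
and $\ell'=0$, which proves the claim.

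Define $j^{(0)}$ by $\mathcal T(j^{(0)},\ell)=(PR,\int\mu R\,q\,dq)$. By the claim, $Lj^{(0)}=0$. The function $R'=R-j^{(0)}$ satisfies $PR'=0$ and $\int\mu R'q\,dq=0$. Because of the first identity, $R'=\{\Psi,F\}$ with:
\[
 F=\frac1{2\pi\Omega}\int_0^{2\pi}\theta\,R'\circ T_\theta\,d\theta.
\]
Define $j^{(1)}$ by $\mathcal T(j^{(1)},\ell)=(F,0)$. By the claim again, $Lj^{(1)}=R'$.
\end{proof}

Let $\mathcal L_0=\pa_t-\X_0'(U_0)$ be the linearization of the decoupled system. The next lemma gives an approximate inverse on sources which are regular with respect to $S$.

\begin{lemma}\label{slowlem}
Let $2\le k\le N-r$ and $\nu\ge4/3$, and let $\ve$ be small depending on $N$. If $|R|_{k,S}\le\jt^{-\nu-1}$, then there is $w$ with:
\[
 |w|_{k-2,S}\le C\jt^{-\nu},\qquad|\mathcal L_0w-R|_{k-2,S}\le C\jt^{-\nu-2}.
\]
\end{lemma}

\begin{proof}
The surface equations are \eqref{model} with $h=h^0$, $V=V^0$, $a=g+(\pa_t+V^0\cdot\nabla)B^0$ and $F=(R_h,R_\varphi-B^0R_h)$. By \eqref{disp}, Lemma \ref{surflem} applies with $\lambda=1$ and all four vector fields. It solves these equations exactly, and $(\eta,\phi)=(\eta,\psi+B^0\eta)$ has the required bound.

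For each ring we apply Lemma \ref{staticlem} to $R_J(t)$ and set:
\[
 j(t)=j^{(1)}(t)-\int_t^\infty j^{(0)}(\tau)\,d\tau,\qquad
 \zeta(t)=-\int_t^\infty\big(W_{\mu j}+R_Z\big)(\tau)\,d\tau.
\]
Then $j=O(\jt^{-\nu})$ and, since $\nu>1$, $\zeta=O(\jt^{1-\nu})$. The same bounds hold after applying $\Gamma^\alpha$. The equation for $\zeta$ holds exactly, and $(\pa_t+L)j-R_J=\pa_tj^{(1)}$. On the rings $\jt\pa_t=\pa_t+2S$, so this error is $O(\jt^{-\nu-2})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{appprop}]
Let $k_l=N-r-l(r+2)$ and $\nu_l=\frac43+\frac l4$. We construct $U_l$ with:
\begin{equation}\label{appind}
 |U_l-U_0|_{k_l,S}\le C_lD^{-1/10}\jt^{-4/3},\qquad
 |\F(U_l)|_{k_l,S}\le C_lD^{-1/10}\jt^{-\nu_l-1}.
\end{equation}
For $l=0$ this follows from \eqref{X10}, since $\F(U_0)=-\X_1(U_0)$ and $\jt^{\delta-1}d^{-3/2}\le D^{-1/10}\jt^{-7/3}$.

Given $U_l$, let $w$ be obtained from Lemma \ref{slowlem} with source $-\F(U_l)$, and put $U_{l+1}=U_l+w$. Then:
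\[
 \F(U_{l+1})=\big(\F(U_l)+\mathcal L_0w\big)
 -\int_0^1\big(\X_0'(U_l+\tau w)-\X_0'(U_0)\big)w\,d\tau-\int_0^1\X_1'(U_l+\tau w)w\,d\tau.
\]
By Lemma \ref{slowlem}, \eqref{X0} and \eqref{X1}:
\[
 |\F(U_{l+1})|_{k_{l+1},S}\le CD^{-1/10}\jt^{-\nu_l}\big(\jt^{-2}+\jt^{2\delta-4/3}+\jt^{\delta-3/2}\big)
 \le CD^{-1/10}\jt^{-\nu_l-5/4}.
\]
This proves \eqref{appind} for $l+1$. We take $U_a=U_l$ with $l=12M$, and $N$ so large that $k_{12M}\ge m+3r$.
\end{proof}

\appendix

\section{Existence of stable rings}\label{ringsec}

Thin rings were first constructed by Fraenkel \cite{Fraenkel}, and uniqueness and orbital stability for power-type profiles are proved in \cite{Cao}. The planar quadratic form used below is studied in detail in \cite{GS1}. Since we need smooth profiles and the condition \eqref{arnold}, we include a proof.

\begin{prop}\label{ringprop}
Let $f_0\in C^\infty(\R)$ vanish on $(-\infty,0]$, with $f_0'>0$ on $(0,\infty)$. For every small $\tau>0$ there is a stable ring with $f=\tau^{-2}f_0$. Multiplying the velocity of a stable ring by a positive constant gives another stable ring, so every speed $W>0$ occurs.
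\end{prop}

\begin{proof}
The last statement holds because replacing $(\Psi,f,W)$ by $(c\Psi,cf(\cdot/c),cW)$ leaves $\mu$ unchanged.

\emph{The planar vortex.} Let $\Psi_0(p)$, $p\in\R^2$, be the radial solution of $-\Delta\Psi_0=f_0(\Psi_0)$ with $\Psi_0(0)=1$. It has a nondegenerate maximum at the origin, has negative radial derivative elsewhere, and tends to $-\infty$. Let it vanish at $|p|=R_0$, and let $\mathcal B=\{|p|\le3R_0\}$. Put $\mu_0=f_0'(\Psi_0)$, and let $\G_0$ be convolution with $-\frac1{2\pi}\log|p|$.

On the angular mode $l\ge1$, the operator $\G_0$ has the positive kernel $\frac1{2l}\min(|p|/|p'|,|p'|/|p|)^l$. Since $\nabla\Psi_0=\G_0(\mu_0\nabla\Psi_0)$, the operator $\mathcal K=\sqrt{\mu_0}\,\G_0\sqrt{\mu_0}$ on the mode $l=1$ has the eigenfunction $\sqrt{\mu_0}\,|\nabla\Psi_0|$, which is positive for $0<|p|<R_0$, with eigenvalue $1$. By the Perron--Frobenius theorem this eigenvalue is the largest one and is simple. Comparing kernels, $\mathcal K$ has norm at most $1/l$ on the mode $l$. So on functions with no radial part:
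\begin{equation}\label{planar}
 \langle\mathcal Ku,u\rangle\le\|u\|_{L^2}^2,\quad\text{ with equality only if }u=\sqrt{\mu_0}\,\ell\cdot\nabla\Psi_0,\ \ell\in\R^2.
\end{equation}

\emph{Existence.} Let $q=(\frac12,0)+\tau p$. If $\varrho$ is the distance between two points in the $(|x|,z)$ half-plane, then near $q=(\frac12,0)$ the kernel of $\G$ has the classical expansion (see \cite{FS}):
\[
 \frac{\sqrt{|x||x'|}}{2\pi}\Big(\log\frac{8\sqrt{|x||x'|}}\varrho-2+O(\varrho^2|\log\varrho|)\Big).
\]
Let $\G_\tau$ be the integral operator in the variable $p$ whose kernel is this function minus the constant $\frac1{2\pi}(\log(8/\tau)-2)$. Then $\G_\tau\to\G_0$ in norm, as operators from $L^2(\mathcal B)$ to $L^\infty(2\mathcal B)$. Also $-(\pa_1^2+(1+2\tau p_1)^{-1}\pa_2^2)\G_\tau=1$. By Schauder estimates the convergence therefore holds from $C^1$ functions supported in $|p|\le2R_0$ to $C^2(\mathcal B)$.

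Let $\mathcal PF=F-F(0)-p_1\pa_1F(0)$. Among functions in $C^2(\mathcal B)$ which are even in $p_2$, consider:
\begin{equation}\label{ift}
 \Psi=1+\mathcal P\G_\tau f_0(\Psi).
\end{equation}
For $\tau=0$ it is solved by $\Psi_0$. The linearization $1-\mathcal P\G_0\mu_0$ is a compact perturbation of the identity and preserves angular modes. Let $F$ be in its kernel. The modes $l\ge2$ of $F$ vanish because $\|\mathcal K\|\le\frac12$ there. The modes $l=0,1$ solve $-\Delta F=\mu_0F$ and vanish at the origin together with their gradients, so they vanish by uniqueness for the radial ordinary differential equation. The implicit function theorem gives solutions $\Psi_\tau$ of \eqref{ift} with $\Psi_\tau\to\Psi_0$ in $C^2(\mathcal B)$. They are smooth by elliptic regularity.

Since $p_1$ is an affine function of $\rho$, \eqref{ift} has the form \eqref{steady}. For small $\tau$ the set $K=\{\Psi_\tau\ge\Psi_0|_{|p|=2R_0}\}$ is a disc on which $\Psi_\tau$ has a single critical point, which is a nondegenerate maximum. With $A=\G\bar\xi$, \eqref{moments} and an integration by parts give:
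\[
 W\int\bar\xi\,dq=\int\bar\xi\,\pa_\rho A\,dq=\frac12\int_\R(\pa_\rho A)^2\big|_{\rho=0}\,dz+\int\frac{(\pa_zA)^2}{4\rho^2}\,dq>0.
\]

\emph{Stability.} The orthogonality conditions include $\int\sqrt\mu\,u=0$, so the constant subtracted from the kernel does not contribute. In the variable $p$, \eqref{arnold} is thus the same inequality for $\G_\tau$ and $f_0'(\Psi_\tau)$. Suppose that it fails for unit vectors $u_\tau$ along a sequence $\tau\to0$. A weak limit $u$ satisfies $\langle\mathcal Ku,u\rangle\ge1\ge\|u\|_{L^2}^2$. Moreover $\sqrt{\mu_0}\,u$ is orthogonal to $p_1$, $p_2$ and all powers of $\Psi_0$, hence to all radial functions. By \eqref{planar}, $\sqrt{\mu_0}\,u=\ell\cdot\nabla f_0(\Psi_0)$ with $\ell\ne0$. But then $\int\sqrt{\mu_0}\,u\,p\,dp=-\ell\int f_0(\Psi_0)\,dp\ne0$, a contradiction.
\end{proof}

\section{Irrotational solutions}\label{irrsec}

Let $g=1$, and let $\underline\Gamma$ range over $\pa_1$, $\pa_2$, $\pa_y$, $S+y\pa_y$ and $x_1\pa_2-x_2\pa_1$. We use the global existence theorem of \cite{GMS,Wu2011} in the following form. It is the case of zero vorticity in \cite[Theorem 2.2]{GP}, together with the bounds of \cite[Section 2.4]{GP} which are established in its proof.

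\begin{theorem}\label{gpthm}
For every $N_1$ there are $N_0$, $\bar\ve>0$ and $C$ so that irrotational data with:
\begin{equation}\label{gpdata}
 \sum_{|\alpha|\le N_0}\|\underline\Gamma^\alpha v(0)\|_{L^2(\D_0)}+\|\underline\Gamma^\alpha h(0)\|_{L^2(\R^2)}\le\ve_0\le\bar\ve
\end{equation}
have a global solution, and for $|\alpha|\le N_1$:
\[
 \|\underline\Gamma^\alpha v\|_{L^2(\D_t)}+\|\underline\Gamma^\alpha h\|_{L^2}\le C\ve_0\jt^\delta,\qquad
 \|\underline\Gamma^\alpha v\|_{L^\infty(\D_t)}+\|\underline\Gamma^\alpha h\|_{L^\infty}\le C\ve_0\jt^{-1}.
\]
\end{theorem}

\begin{prop}\label{irrprop}
Given $N$ and $\ve$, if $N_1$ is large, $\ve_0$ is small and the data are axisymmetric, then this solution is $(N,\ve)$-dispersive.
\end{prop}

\begin{proof}
The solution is axisymmetric by uniqueness. Suppose first that $\Gamma^\alpha$ contains no factor $\pa_t$. Then the chain rule and the trace theorem give \eqref{disp} with $C\ve_0$ in place of $\ve$, and also $\|\Gamma^\alpha(V,B)\|_{L^2}\le C\ve_0\jt^\delta$. It remains to add time derivatives.

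For $F$ on $\R^2$, let $\N F=(\N_1F,\N_2F,\N_3F)$ be the trace of the gradient of its decaying harmonic extension to $\D_t$. The operator $\N$ maps $W^{k+2,p}$ to $W^{k,p}$, uniformly in $t$. For $p=2$ this follows from \eqref{dn}, and for $p=\infty$ from the maximum principle and local Schauder estimates. For $\Gamma\in\{\pa_t,\pa_1,\pa_2\}$:
\[
 \Gamma\N F=\N\big(\Gamma F-(\Gamma h)\N_3F\big)+(\Gamma h)\N_3\N F.
\]
For $\Gamma=S$ the same holds with $Sh-h$ in place of $\Gamma h$ and an additional term $-\N F$. So $\Gamma^\alpha\N F$ is bounded in $L^p$ by finitely many norms $\|\Gamma^{\alpha'}F\|_{L^p}$, with constants depending on finitely many norms $\|\Gamma^{\alpha'}h\|_{L^\infty}$. None of these contains more factors $\pa_t$ than $\Gamma^\alpha$ does.

By Bernoulli's law, the trace of $\pa_t\Phi$ is $F_*=-h-\frac12(|V|^2+B^2)$. Therefore:
\[
 \pa_th=B-V\cdot\nabla h,\qquad \pa_t\varphi=F_*+B\pa_th,\qquad \pa_t(V,B)=\N F_*+(\pa_th)\N_3(V,B).
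\]
In each product we put at most one factor in $L^2$ and the others in $L^\infty$. These identities show that the bounds with $l$ factors $\pa_t$ imply the bounds with $l+1$ such factors, with the same powers of $\jt$ and a finite loss of derivatives. The result follows by induction on $l\le N$.
\end{proof}

\end{document}
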